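\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\newcommand{\Pf}{\noindent {\bf Proof}}
\newcommand{\Rk}{\noindent {\bf Remark}}
\newcommand{\Sp}{\mathbb{S}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{coro}{Corollary}[section]

\begin{document}
\title[A sharp second gap for Einstein four-manifolds]{Weitzenb\"ock Formula, Conformally K\"ahler Metrics, and a Sharp Second Gap for Einstein Four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify simply-connected Einstein four-manifolds of scalar curvature $R>0$ on which the mean square of the largest eigenvalue of $W^+$ is at most $\frac{17}{16}(R/6)^2$. They are anti-self-dual, K\"ahler-Einstein, or homothetic to the Chen-LeBrun-Weber metric. This extends the classification under half two-nonnegative curvature operator past the K\"ahler threshold, and it gives the optimal second gap in the Gursky-LeBrun inequality. We also characterize all conformally K\"ahler Einstein metrics of positive scalar curvature by one integral inequality. The proofs use a Weitzenb\"ock formula for the covariant derivative of the conformally weighted Weyl curvature.
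\end{abstract}
\maketitle

\section{Introduction}

Let $(M,g)$ be a compact connected oriented Riemannian four-manifold with scalar curvature $R$. Two-forms on $M$ split into self-dual and anti-self-dual parts, and the block of the curvature operator on $\wedge^+M$ is $\mathfrak{R}^+=\frac{R}{12}+W^+$. We write $w_1\leq w_2\leq w_3$ for the eigenvalues of the trace-free endomorphism $W^+$. Thus $\mathfrak{R}^+$ is two-nonnegative exactly when $w_3\leq R/6$. Throughout, K\"ahler structures are understood to induce the given orientation. For a K\"ahler metric with $R>0$ the eigenvalues are $-\frac{R}{12},-\frac{R}{12},\frac{R}{6}$.

For Einstein metrics, Derdzi\'nski's Weitzenb\"ock formula \cite{Der} shows in two ways that nothing lies between $W^+=0$ and the K\"ahler case.

\begin{thm}\label{known}
Let $(M,g)$ be a simply-connected Einstein four-manifold with $R>0$ and $W^+\not\equiv0$.

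(1). \emph{(Wu \cite{Wu}, Richard-Seshadri \cite{RS})} If $w_3\leq R/6$ everywhere, then $g$ is K\"ahler-Einstein.

(2). \emph{(Gursky-LeBrun \cite{GL})} $\int_M|W^+|^2\geq\int_M R^2/24$, with equality if and only if $g$ is K\"ahler-Einstein.
\end{thm}

In this paper we determine what comes after the K\"ahler case. Consider the scale-invariant quantity
\begin{equation*}
\rho(g)=\frac{\int_M w_3^2}{\int_M (R/6)^2}.
\end{equation*}
By LeBrun \cite{LeBrun12}, up to scale there are only two compact Hermitian Einstein four-manifolds which are not K\"ahler. They are the Chen-LeBrun-Weber metric \cite{CLW} on $\mathbb{C}P^2\#2\overline{\mathbb{C}P^2}$ and the Page metric \cite{Page} on $\mathbb{C}P^2\#\overline{\mathbb{C}P^2}$. Both are conformally K\"ahler, and as recalled in Section 3, their values of $\rho$ are
\begin{equation*}
\rho_{CLW}=1.0608\ldots,\qquad \rho_{Page}=1.0701\ldots.
\end{equation*}

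Our main result is the following.

\begin{thm}\label{main}
Let $(M,g)$ be a simply-connected Einstein four-manifold with $R>0$. If $\rho(g)\leq\frac{17}{16}$, then one of the following holds.

(1). $\rho(g)=0$, and $(M,g)$ is homothetic to $(S^4,g_0)$ or $(\overline{\mathbb{C}P^2},g_{FS})$.

(2). $\rho(g)=1$, and $g$ is K\"ahler-Einstein.

(3). $\rho(g)=\rho_{CLW}$, and $g$ is homothetic to the Chen-LeBrun-Weber metric.
\end{thm}

\Rk: The hypothesis of Theorem \ref{known}(1) implies $\rho(g)\leq1$. By Theorem \ref{main} it can be weakened to $\rho(g)<\rho_{CLW}$, and this constant is optimal. In particular the pointwise bound $w_3\leq\frac{6}{35}R$ suffices. Since $\rho$ is unchanged by finite covers, the theorem applies in general to the universal cover of $M$.

\medskip

If the smallest eigenvalue is used in place of the largest, the argument reaches the Page metric as well. This yields a necessary and sufficient condition.

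\begin{thm}\label{iff}
Let $(M,g)$ be a simply-connected Einstein four-manifold with $R>0$ and $W^+\not\equiv0$. Then $g$ is conformally K\"ahler if and only if
\begin{equation}\label{hyp2}
\int_M w_1^2\leq\frac{15}{14}\int_M\Big(\frac{R}{12}\Big)^2.
\end{equation}
\end{thm}

Since $|W^+|^2\geq\frac32w_3^2$, Theorem \ref{main} also gives the sharp second gap in Theorem \ref{known}(2), and with it a volume bound.

\begin{coro}\label{gap}
Let $(M,g)$ be a simply-connected Einstein four-manifold with $R>0$ which is neither anti-self-dual nor K\"ahler. Then
\begin{equation*}
\int_M|W^+|^2\geq\rho_{CLW}\int_M\frac{R^2}{24},
\end{equation*}
with equality if and only if $g$ is homothetic to the Chen-LeBrun-Weber metric with its complex orientation.
\end{coro}

\begin{coro}\label{volume}
Let $(M,g)$ be a simply-connected four-manifold with $\mathrm{Ric}=3g$ which is neither anti-self-dual nor conformally K\"ahler. Then
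\begin{equation*}
\mathrm{Vol}(M,g)<\frac{16\pi^2}{75}(2\chi+3\tau)(M).
\end{equation*}
In particular, a non-round metric on $S^4$ with $\mathrm{Ric}=3g$ has less than $\frac{8}{25}$ of the volume of the unit sphere.
\end{coro}

The closest earlier results are the following.

(1). Li and Zhang \cite{LZ} weakened the hypothesis of Theorem \ref{known}(1) to $w_2\geq-R/12$. Wu \cite{Wu21} and LeBrun \cite{LeBrun21} proved that $\det W^+>0$ forces $g$ to be conformally K\"ahler, and Catino and Dameno \cite{CD} recently showed that $w_2<w_3$ is enough. All of these conditions are imposed at every point. Our hypotheses put no restriction on $W^+$ at any given point.

(2). Gursky \cite{Gursky00} proved the last statement of Corollary \ref{volume} with the constant $\frac13$. Akutagawa, Endo and Seshadri \cite{AES} lowered it to $\frac13-\epsilon$ for a non-explicit $\epsilon>0$. LeBrun and Ozuch \cite{LO} studied Einstein metrics which are sufficiently close to a conformally K\"ahler Einstein orbifold.

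\medskip

Our proof takes place in a conformal metric $\hat g=u^2g$. The factor $u$ solves a modified Yamabe problem, as in Gursky \cite{Gursky98,Gursky00} and Gursky-LeBrun \cite{GL}. Following LeBrun \cite{LeBrun21}, we work with $A=u^{-3}W_g^+$, which is divergence-free for $\hat g$. The aim is to show that $A$ is parallel, and for this we use a Weitzenb\"ock formula of one order higher than Derdzi\'nski's.

\begin{thm}\label{Weitzenbock}
Let $(M,g)$ be a compact oriented Riemannian four-manifold with trace-free Ricci tensor $E$. Let $A$ be a trace-free symmetric endomorphism of $\wedge^+M$ such that $\delta A=0$ and $W^+=uA$ for some function $u$. Then
\begin{equation*}
\frac53\int_M|\Delta A|^2=\int_M|\nabla^2A|^2+\frac R4|\nabla A|^2+5E_{ij}\langle\nabla_iA,\nabla_jA\rangle.
\end{equation*}
\end{thm}

The term containing $E$ is controlled by the Gauss-Bonnet formula, as in \cite{Gursky98}. The main step is Proposition \ref{firstorder}. It bounds $\int|\Delta A|^2$ by a weighted integral of $|\nabla A|^2$, with a weight small enough to be absorbed by the sharp Sobolev inequality.

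\medskip

\Rk: The constant $\rho_{CLW}$ is optimal, but $\frac{17}{16}$ and $\frac{15}{14}$ are only what our estimates give. In particular we do not prove that $\rho_{Page}$ is the next value of $\rho$ after $\rho_{CLW}$.

\medskip

Section 2 treats divergence-free tensors and contains the proof of Theorem \ref{Weitzenbock}. Theorems \ref{main} and \ref{iff} and the corollaries are proved in Section 3. The appendix constructs three explicit functions which are used there.

\section{Divergence-free Tensors and Proof of Theorem \ref{Weitzenbock}}

For symmetric endomorphisms of $\wedge^+M$ we put $\langle A,B\rangle=\mathrm{tr}(AB)$, and $B_0$ denotes the trace-free part of $B$. We use $|E|^2=E_{ij}E_{ij}$ and $\Delta=\nabla_i\nabla_i$. In this section $A$ is a trace-free symmetric endomorphism of $\wedge^+M$ with $\delta A=0$. If $W^+=uA$, Derdzi\'nski's formula takes the form (see \cite{Der,LeBrun21})
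\begin{equation}\label{Derdzinski}
\Delta A=\frac R2A-6u(A^2)_0.
\end{equation}

Let $\lambda_1\leq\lambda_2\leq\lambda_3$ be the eigenvalues of $A$, and set
\begin{equation*}
a=\lambda_2-\lambda_1,\qquad b=\lambda_3-\lambda_2,\qquad \ell=-\lambda_1.
\end{equation*}
Then $3\ell=2a+b$, $3\lambda_3=a+2b$ and $|A|^2=\frac23(a^2+ab+b^2)$. We will need the endomorphism $S=2bA-6(A^2)_0$. In an eigenframe of $A$,
\begin{equation}\label{S}
S=\tfrac23a\,\mathrm{diag}(-2a-4b,\ a-b,\ a+5b),\qquad |S|^2=\tfrac83a^2(a^2+4ab+7b^2).
\end{equation}

A suitably oriented orthonormal frame of $\wedge^+M$ determines almost complex structures with $J_1J_2=J_3$. Let $q_{kl}$ be the one-form $X\mapsto(\nabla_XA)_{kl}$, regarded as a vector. The equation $\delta A=0$ reads
\begin{equation}\label{div}
J_1q_{1l}+J_2q_{2l}+J_3q_{3l}=0,\qquad l=1,2,3.
\end{equation}
The next lemma is essentially contained in \cite{Der}, see also \cite{LZ,CD}.

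\begin{lemma}\label{frame}
(1). Where $a,b>0$, there are one-forms $p_1,p_2,p_3$ with the same lengths as $q_{23},q_{13},q_{12}$, such that
\begin{equation*}
d\lambda_1=-p_2-p_3,\qquad d\lambda_2=p_3-p_1,\qquad d\lambda_3=p_1+p_2.
\end{equation*}
Consequently
\begin{equation}\label{dadb}
da=-p_1+p_2+2p_3,\qquad db=2p_1+p_2-p_3,
\end{equation}
and $|\nabla A|^2=N(p)$, where, with products denoting inner products,
\begin{equation*}
N(p)=4(p_1^2+p_2^2+p_3^2)+2p_1p_2-2p_1p_3+2p_2p_3.
\end{equation*}

(2). If $A$ is $C^2$ and $a,b>0$ almost everywhere, then in the sense of distributions
\begin{equation}\label{ell}
\Delta\ell\geq-(\Delta A)_{11}+\frac{2|d\ell|^2}{3\ell}.
\end{equation}
\end{lemma}

\Pf. In an eigenframe $q_{ll}=d\lambda_l$. Put $p_1=-J_1q_{23}$, $p_2=J_2q_{13}$ and $p_3=-J_3q_{12}$. Applying $J_l$ to \eqref{div} gives (1).

Where $a,b>0$, the second variation formula for a simple eigenvalue gives
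\begin{equation*}
\Delta\ell+(\Delta A)_{11}=\frac{2|p_2|^2}{a+b}+\frac{2|p_3|^2}{a}\geq\frac{2|p_2+p_3|^2}{2a+b}=\frac{2|d\ell|^2}{3\ell}.
\end{equation*}
Locally $\ell$ is the maximum of a family of functions which is bounded in $C^2$. So $\ell$ is semiconvex, and $\Delta\ell$ is a measure with nonnegative singular part. This proves (2).
\qed

\begin{lemma}\label{Gram}
The trace-free part of $G_{ij}=\langle\nabla_iA,\nabla_jA\rangle$ has norm at most $\frac12|\nabla A|^2$.
\end{lemma}

\Pf. Diagonalize $G$ in an oriented orthonormal basis $e_0,\ldots,e_3$. Put $Q_i=\nabla_{e_i}A$ and $y_i=|Q_i|$. We may assume $y_0\geq y_1\geq y_2\geq y_3$ and $y_0>0$. Choose the frame of $\wedge^+M$ so that $J_ie_0=e_i$.

The components of \eqref{div} along $e_1,e_2,e_3$ say that $Q_0=\sum_{i=1}^3L_iQ_i$, where $(L_i)_{mk}=\epsilon_{ikm}$ are the standard generators of $\mathfrak{so}(3)$. Adding the transpose gives $2Q_0=\sum[L_i,Q_i]$. Taking the inner product with $Q_0$, we get
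\begin{equation*}
2y_0\leq c_1y_1+c_2y_2+c_3y_3,\qquad c_i=|[L_i,Q_0]|/y_0.
\end{equation*}
Trace-free symmetric matrices form the spin two representation of $\mathfrak{so}(3)$, so $c_i\leq2$ and $\sum c_i^2=6$. Rearranging the $c_i$ in decreasing order does not decrease the right hand side, and afterwards $c_2^2+c_3^2\leq4$. Hence $y_0\leq y_1+z$, where $z^2=y_2^2+y_3^2$.

Clearly also $y_1\leq y_0+z$ and $z\leq y_0+y_1$. Heron's formula for the triangle with sides $y_0,y_1,z$ now gives
\begin{equation*}
|G|^2\leq y_0^4+y_1^4+z^4\leq\tfrac12(y_0^2+y_1^2+z^2)^2=\tfrac12(\mathrm{tr}\,G)^2.
\end{equation*}
Therefore $|G|^2-\frac14(\mathrm{tr}\,G)^2\leq\frac14|\nabla A|^4$.
\qed

\medskip

\Pf\ of Theorem \ref{Weitzenbock}. Let $\Sp_\pm$ be the local half-spinor bundles, and let $\Sp_+^k$ be the $k$-th symmetric power of $\Sp_+$. After complexification, $T^*M=\Sp_-\otimes\Sp_+$ and $A$ is a section of $\Sp_+^4$. The condition $\delta A=0$ says that $Q=\nabla A$ lies in the summand $\Sp_-\otimes\Sp_+^5$ of $T^*M\otimes\Sp_+^4$. Consider the twisted Dirac operator
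\begin{equation*}
D:\Gamma(\Sp_-\otimes\Sp_+^5)\rightarrow\Gamma(\Sp_+\otimes\Sp_+^5)=\Gamma(\Sp_+^6\oplus\Sp_+^4).
\end{equation*}
These bundles are globally defined even if $M$ is not spin. We claim that
\begin{equation}\label{DQ}
|DQ|^2=\tfrac53|\Delta A|^2.
\end{equation}

The $\Sp_+^6$ component of $DQ$ comes from the component of $\nabla^2A$ in $\wedge^+M\otimes\Sp_+^4$. By the Ricci identity it is an equivariant linear function of $RA$ and $W^+\otimes A=uA\otimes A$. It vanishes, because $\Sp_+^6$ occurs neither in $\Sp_+^4$ nor in $\mathrm{Sym}^2(\Sp_+^4)=\Sp_+^8\oplus\Sp_+^4\oplus\mathbb{C}$.

Let $\pi$ be the projection to $\Sp_+^4$. This representation occurs once in $T^*M\otimes\Sp_-\otimes\Sp_+^5$. So there is a constant $c$ such that $|\pi(e\cdot P)|^2=c|P(e)|^2$ for all vectors $e$ and all $P\in\Sp_-\otimes\Sp_+^5$, and $|\pi DQ|^2=c|\Delta A|^2$. Sum the first identity over orthonormal bases of $TM$ and of the $12$-dimensional space $\Sp_-\otimes\Sp_+^5$. Clifford multiplication by a unit vector is an isometry and $\pi$ has rank $5$, so $4\cdot5=12c$. This proves \eqref{DQ}.

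The Lichnerowicz formula \cite{LM} reads $D^2=\nabla^*\nabla+\frac R4+\mathcal{F}$, where $\mathcal{F}$ is the Clifford contraction of the curvature of the twisting bundle. For the twisting bundle $\Sp_+$ this is the Bochner formula on one-forms, so in that case $\mathcal{F}=E$. The curvature of $\Sp_+^5\subset\Sp_+^{\otimes5}$ is the sum of the curvatures of the five factors, and $Q$ is symmetric in these factors. Hence $\langle\mathcal{F}Q,Q\rangle=5E_{ij}G_{ij}$. The theorem follows by integrating $\langle D^2Q,Q\rangle$ and using \eqref{DQ}.
\qed

\medskip

Combining the theorem with the usual refined Kato inequality for spinors, we get

\begin{coro}\label{Kato}
Under the hypotheses of Theorem \ref{Weitzenbock}, $Q=\nabla A$ satisfies
\begin{equation*}
\int_M\frac65\big|\nabla|Q|\big|^2+\Big(\frac R4-\frac52|E|\Big)|Q|^2\leq\frac52\int_M|\Delta A|^2.
\end{equation*}
\end{coro}

\Pf. Let $T_i=\nabla_iQ+\frac14e_i\cdot DQ$. Then $|T|^2=|\nabla Q|^2-\frac14|DQ|^2$. Also $\sum e_i\cdot T_i=0$, which gives $|T_i|^2\leq\frac34|T|^2$ for each $i$ and any orthonormal basis. Hence almost everywhere
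\begin{equation*}
\big|\nabla|Q|\big|^2\leq\Big(\frac{\sqrt3}2|T|+\frac14|DQ|\Big)^2\leq\frac56\Big(|T|^2+\frac34|DQ|^2\Big).
\end{equation*}
By \eqref{DQ} this says that $\frac65|\nabla|Q||^2\leq|\nabla Q|^2+\frac56|\Delta A|^2$. Now apply Theorem \ref{Weitzenbock} and Lemma \ref{Gram}.
\qed

\section{Proof of Theorem \ref{main} and Theorem \ref{iff}}

Both theorems will follow from

\begin{prop}\label{degenerate}
Let $(M,g)$ be an Einstein four-manifold with $R>0$ which satisfies either $\rho(g)\leq\frac{17}{16}$ or \eqref{hyp2}. Then $W^+$ has a repeated eigenvalue at every point.
\end{prop}

We argue by contradiction. Einstein metrics are real analytic \cite[Chapter 5]{Besse}, and so is the discriminant of $W^+$. Thus, until Proposition \ref{degenerate} is proved, we assume that
\begin{equation*}
w_1<w_2<w_3\quad\text{almost everywhere.}
\end{equation*}
Normalize $R=12$, and let $d\mu=dv_g/\mathrm{Vol}(M,g)$. We first choose the conformal factor, by a variant of the argument in \cite{Gursky00,GL}.

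\begin{lemma}\label{gauge}
There are a constant $\kappa\geq0$ and a positive function $u\in C^2(M)$ with $\int_Mu^4d\mu=1$, such that
\begin{equation*}
-\Delta u+2u-\tfrac23(w_3-w_2)u=-\kappa u^3.
\end{equation*}
\end{lemma}

\Pf. In this proof we use the notation of Section 2 with $A=W^+$. Let $-\kappa$ be the infimum of
\begin{equation*}
I(\psi)=\int_M\Big(|\nabla\psi|^2+\big(2-\tfrac23b\big)\psi^2\Big)d\mu
\end{equation*}
subject to $\int_M\psi^4d\mu=1$. By \eqref{Derdzinski}, $\Delta W^+=S+(6-2b)W^+$. Since $S_{11}\leq0$, \eqref{ell} gives
\begin{equation*}
\Delta\ell\geq(6-2b)\ell+\frac{2|d\ell|^2}{3(\ell+t)}
\end{equation*}
for every $t>0$. Put $\psi_t=(\ell+t)^{1/3}$. Multiplying by $1/(3\psi_t)$ and integrating by parts, we get
\begin{equation*}
\int_M\Big(|\nabla\psi_t|^2+\big(2-\tfrac23b\big)\frac{\ell}{\psi_t}\Big)d\mu\leq0.
\end{equation*}
As $0\leq\psi_t^2-\ell/\psi_t\leq t^{2/3}$, we have $I(\psi_t)\leq Ct^{2/3}$. On the other hand $\int\psi_t^4d\mu\geq\int\ell^{4/3}d\mu>0$. Letting $t\rightarrow0$ gives $\kappa\geq0$.

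The infimum is therefore strictly below the positive threshold at which concentration can occur, and $b$ is Lipschitz. The standard existence theory for Yamabe type equations \cite[Chapter 5]{Aubin} provides a positive minimizer of class $C^2$.
\qed

\medskip

From now on let
\begin{equation*}
\hat g=u^2g,\qquad A=u^{-3}W_g^+,\qquad Q=\nabla A,
\end{equation*}
and let $a,b,\ell,S$ refer to this $A$. Derivatives and norms are those of $\hat g$. Integrals and the $L^p$ norms $\|\cdot\|_p$ are taken with respect to the probability measure $u^4d\mu$. We write $\hat R$ and $E$ for the scalar curvature and the trace-free Ricci tensor of $\hat g$.

We have $W^+_{\hat g}=uA$. The conformal covariance of the equation $\delta W^+=0$ gives $\delta_{\hat g}A=0$, see \cite{LeBrun21}. So Section 2 applies. The identities there involve at most two derivatives of $u$, and hence hold for $u\in C^2$ by approximation.

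Lemma \ref{gauge} and \eqref{Derdzinski} give
\begin{equation}\label{eqA}
\hat R=4ub-6\kappa,\qquad \Delta A=uS-3\kappa A.
\end{equation}
Put $Z=d\log u$. Since $u^{-2}\hat g$ has scalar curvature $12$,
\begin{equation}\label{equ}
\Delta u=2u|Z|^2+\frac2u-\frac{\hat R}6u\geq2u|Z|^2-\frac23bu^2.
\end{equation}
An Einstein metric minimizes the Yamabe functional in its conformal class \cite{Obata,Aubin}. Thus every Lipschitz function $\psi$ satisfies
\begin{equation}\label{Sobolev}
2\|\psi\|_4^2\leq\int|\nabla\psi|^2+\frac{\hat R}6\psi^2.
\end{equation}

\begin{lemma}\label{budget}
Let $\sigma=\frac1{36}\int u^2a(a+4b)$. Then
\begin{equation*}
\tfrac1{12}\|E\|_2^2+\theta\sigma+\kappa\leq\varepsilon,
\end{equation*}
where $(\theta,\varepsilon)=(1,\frac1{16})$ if $\rho(g)\leq\frac{17}{16}$, and $(\theta,\varepsilon)=(4,\frac1{14})$ if \eqref{hyp2} holds.
\end{lemma}

\Pf. By the Gauss-Bonnet formula, $\int(\frac1{24}R^2-\frac12|E|^2)dv$ is conformally invariant. Hence $\int(\hat R/12)^2=1+\frac1{12}\|E\|_2^2$. Taking $\psi=1$ in \eqref{Sobolev} gives $\int\hat R\geq12$. So by \eqref{eqA},
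\begin{equation*}
\int\frac{u^2b^2}9=\int\Big(\frac{\hat R}{12}+\frac\kappa2\Big)^2\geq1+\frac1{12}\|E\|_2^2+\kappa.
\end{equation*}
The two hypotheses say that $\int u^2\lambda_3^2/4\leq\frac{17}{16}$ and $\int u^2\lambda_1^2\leq\frac{15}{14}$, respectively. It remains to note that
\begin{equation*}
\frac{\lambda_3^2}4=\frac{b^2}9+\frac{a(a+4b)}{36},\qquad \lambda_1^2\geq\frac{b^2}9+\frac{a(a+4b)}9.
\end{equation*}
\qed

\medskip

Next we estimate $\Delta A$. Define
\begin{equation*}
h(a,b)=\frac2{25}\,b+\frac{11}{40}\sqrt{a(a+4b)}.
\end{equation*}
The estimate comes from the divergence of a vector field, whose coefficients are supplied by the following elementary lemma. In its statement $p_1,p_2,p_3$ are real variables. For a function $\phi(a,b)$ we write $d\phi=\phi_a\,da+\phi_b\,db$, where $da$ and $db$ are the linear forms in \eqref{dadb}.

\begin{lemma}\label{multiplier}
There are continuous nonnegative functions $m,n,F$ on the quadrant $a,b\geq0$ with the following properties. The quadrant is a union of four closed sectors, on each of which $m,n,F$ are homogeneous polynomials of degrees $2,2,3$. Moreover $m(a,0)=0$, $F>0$ for $a>0$, and

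(1). $a\big[(b-a)m+2(a+2b)n\big]-bF\geq4a^2(a^2+4ab+7b^2)$;

(2). $n\leq4a^2+\frac{15}2ab$;

(3). on each sector, for $a,b>0$ and $p\in\mathbb{R}^3$,
\begin{equation*}
hN(p)+B(p)-\frac{(L+dF)^2}{8F}\geq0,
\end{equation*}
where $L=-m(p_1+p_2)+n(p_2+p_3)$ and
\begin{equation*}
B(p)=-(p_1+p_2)dm+(p_2+p_3)dn-\frac{2m}bp_1^2+\frac{2(n-m)}{a+b}p_2^2+\frac{2n}ap_3^2.
\end{equation*}
\end{lemma}

The proof is given in the appendix.

\begin{prop}\label{firstorder}
If $\kappa\leq\frac13$, then
\begin{equation*}
\int|\Delta A|^2\leq\int\big(uh(a,b)+6\kappa+9\kappa^2\big)|Q|^2.
\end{equation*}
\end{prop}

\Pf. Let $V$ be the endomorphism which equals $\mathrm{diag}(-n,0,-m)$ in an eigenframe of $A$. It is well defined and continuous, because $n=0$ when $a=0$, and $m=0$ when $b=0$. Where $a,b>0$, the diagonal entries of $\nabla V$ are $-dn,0,-dm$, and the off-diagonal entries are
\begin{equation*}
-\frac mb\,q_{23},\qquad\frac{n-m}{a+b}\,q_{13},\qquad\frac na\,q_{12}.
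\end{equation*}
The three coefficients are $O(|A|)$, and matrices with a repeated eigenvalue form a set of codimension two. So $V$ is a locally Lipschitz function of $A$, and
\begin{equation*}
X=u\langle V,\nabla A\rangle+F\,du
\end{equation*}
is a Lipschitz one-form on all of $M$.

By Lemma \ref{frame}, $\langle V,\nabla A\rangle=L$ and $\langle\nabla V,\nabla A\rangle=B(p)$ almost everywhere. (On the set where $(a,b)$ lies on the ray between two sectors, $d(a/b)=0$ almost everywhere, so the formulas of either sector may be used.) By \eqref{eqA} and \eqref{equ},
\begin{equation*}
\begin{split}
\mathrm{div}X\geq{}&u\big[B(p)+\langle Z,L+dF\rangle+2F|Z|^2\big]\\
&+u^2\big[\langle V,S\rangle-\tfrac23bF\big]-3\kappa u\langle V,A\rangle.
\end{split}
\end{equation*}
Complete the square in $Z$, and apply Lemma \ref{multiplier}(3) to each of the four components of the one-forms $p_i$. This shows that the first bracket is at least $-h|Q|^2$. By \eqref{S} and Lemma \ref{multiplier}(1), the second bracket is at least $|S|^2$. By Lemma \ref{multiplier}(2),
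\begin{equation*}
3\langle V,A\rangle=(2a+b)n-(a+2b)m\leq4a(a+2b)(2a+b)-a^2b.
\end{equation*}
Since $\int\mathrm{div}X=0$, we obtain
\begin{equation}\label{step1}
\int u^2|S|^2\leq\int uh|Q|^2+4\kappa\int ua(a+2b)(2a+b)-\kappa\int ua^2b.
\end{equation}

It remains to handle the terms containing $\kappa$. By \eqref{S}, \eqref{ell} and \eqref{eqA}, we have $\Delta\ell\geq\frac43ua(a+2b)-3\kappa\ell$. Multiplying by $9\ell=3(2a+b)$ and integrating gives
\begin{equation}\label{step2}
4\int ua(a+2b)(2a+b)\leq3\kappa\int(2a+b)^2.
\end{equation}
Squaring $uS=\Delta A+3\kappa A$ and integrating gives
\begin{equation}\label{step3}
\int|\Delta A|^2=\int u^2|S|^2+6\kappa\int|Q|^2-9\kappa^2\int|A|^2.
\end{equation}
Since $3(2a+b)^2-9|A|^2=9a^2-3(a-b)^2$, it follows from \eqref{step1}, \eqref{step2} and \eqref{step3} that
\begin{equation*}
\int|\Delta A|^2\leq\int(uh+6\kappa)|Q|^2+9\kappa^2\int a^2-\kappa\int ua^2b.
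\end{equation*}
Finally $|da|^2\leq2|Q|^2$ and $\hat R\leq4ub$, so \eqref{Sobolev} gives
\begin{equation*}
\int a^2\leq\|a\|_4^2\leq\int|Q|^2+\frac13\int ua^2b.
\end{equation*}
The proposition follows because $3\kappa^2\leq\kappa$.
\qed

\medskip

\Pf\ of Proposition \ref{degenerate}. First, $Q\not\equiv0$. Otherwise $A$ would be parallel with distinct eigenvalues, and $\wedge^+M$ would have local parallel frames. This would force $uA=W^+_{\hat g}=0$.

By Lemma \ref{budget}, $\kappa\leq\varepsilon\leq\frac1{14}$, so Proposition \ref{firstorder} applies. Combine it with Corollary \ref{Kato}, and with \eqref{Sobolev} for $\psi=|Q|$. Since $\frac14-\frac65\cdot\frac16=\frac1{20}$, we get
\begin{equation*}
\frac{12}5\|Q\|_4^2\leq\int\Big[\frac52|E|+\frac52\big(uh+6\kappa+9\kappa^2\big)-\frac{\hat R}{20}\Big]|Q|^2.
\end{equation*}
By \eqref{eqA} the terms in $ub$ cancel, and the bracket equals
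\begin{equation*}
\frac52|E|+\frac{11}{16}u\sqrt{a(a+4b)}+\frac{153}{10}\kappa+\frac{45}2\kappa^2.
\end{equation*}
Applying the Cauchy-Schwarz inequality and dividing by $\|Q\|_4^2$, we find
\begin{equation}\label{final}
\frac{12}5\leq\frac52\|E\|_2+\frac{33}8\sqrt\sigma+\frac{153}{10}\kappa+\frac{45}2\kappa^2.
\end{equation}

Define $c>0$ by $c^2=\varepsilon\big(75+\frac{1089}{64\theta}\big)$. In the two cases of Lemma \ref{budget}, $c^2=5.750\ldots$ and $c^2=5.660\ldots$. Both are less than $5.76$, so $c<\frac{12}5$. By that lemma and the Cauchy-Schwarz inequality,
\begin{equation*}
\begin{split}
\frac52\|E\|_2+\frac{33}8\sqrt\sigma&\leq c\sqrt{1-\kappa/\varepsilon}\leq c\sqrt{1-14\kappa}\\
&\leq c\Big(1-7\kappa-\frac{49}2\kappa^2\Big)<\frac{12}5-\frac{84}5\kappa-\frac{294}5\kappa^2.
\end{split}
\end{equation*}
Since $\frac{84}5>\frac{153}{10}$ and $\frac{294}5>\frac{45}2$, this contradicts \eqref{final}.
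\qed

\medskip

\Pf\ of Theorems \ref{main} and \ref{iff}. If $W^+\equiv0$, then $\rho(g)=0$, and $(M,g)$ is homothetic to $S^4$ or $\overline{\mathbb{C}P^2}$ by Hitchin's theorem \cite[Theorem 13.30]{Besse}.

Suppose $W^+\not\equiv0$. Derdzi\'nski \cite[Proposition 5]{Der} proved that if $W^+$ has a repeated eigenvalue at every point of such an Einstein manifold, then $W^+$ vanishes nowhere and $|W^+|^{2/3}g$ is K\"ahler on $M$ or on a double cover. As $M$ is simply-connected, Proposition \ref{degenerate} shows that either hypothesis makes $g$ conformally K\"ahler.

Now let $g$ be any conformally K\"ahler Einstein metric with $R>0$. By \cite{LeBrun12} it is K\"ahler-Einstein, or homothetic to the Page or the Chen-LeBrun-Weber metric. In each case the K\"ahler metric $k$ in the conformal class has scalar curvature $s>0$ \cite{LeBrun97}. Hence $w_3=-2w_1$ and $|W^+|^2=\frac32w_3^2$, so that
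\begin{equation*}
\rho(g)=\frac{\int_Mw_1^2\,dv_g}{\int_M(R/12)^2\,dv_g}=\frac{\int_M|W^+|^2\,dv_g}{\int_M(R^2/24)\,dv_g}.
\end{equation*}
This equals $1$ if $g$ is K\"ahler-Einstein. In general, put $\mathcal{A}=\frac1{32\pi^2}\int_Ms^2dv_k$. By conformal invariance $\int_M|W^+|^2dv_g=\frac{4\pi^2}3\mathcal{A}$. The formula
\begin{equation}\label{HT}
4\pi^2(2\chi+3\tau)=\int_M\Big(2|W^+|^2+\frac{R^2}{24}\Big)dv_g
\end{equation}
then gives
\begin{equation*}
\rho(g)=\frac{\mathcal{A}}{3(2\chi+3\tau)-2\mathcal{A}}.
\end{equation*}
For the two exceptional metrics, $\mathcal{A}$ is the minimum of an explicit rational function \cite{CLW,LeBrun97}, evaluated in \cite{Hall}. The Chen-LeBrun-Weber metric has $2\chi+3\tau=7$ and $\mathcal{A}=7.1364\ldots$. The Page metric has $2\chi+3\tau=8$ and $\mathcal{A}=8.1786\ldots$. Therefore
\begin{equation*}
1<\rho_{CLW}<\frac{17}{16}<\rho_{Page}<\frac{15}{14}.
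\end{equation*}
So \eqref{hyp2} holds in all three cases, while $\rho\leq\frac{17}{16}$ excludes exactly the Page metric. Both theorems follow.
\qed

\medskip

\Pf\ of Corollaries \ref{gap} and \ref{volume}. Since $|W^+|^2\geq\frac32w_3^2$, we have $\int_M|W^+|^2\geq\rho(g)\int_MR^2/24$, with equality for the Chen-LeBrun-Weber metric. Corollary \ref{gap} now follows from Theorem \ref{main}.

In Corollary \ref{volume} we have $\rho(g)>\frac{17}{16}$ and $R=12$. So \eqref{HT} gives $4\pi^2(2\chi+3\tau)>\frac{75}4\mathrm{Vol}(M,g)$. For the last statement, note that $S^4$ carries no K\"ahler metric and that the unit sphere has volume $8\pi^2/3$.
\qed

\section{Appendix: Proof of Lemma \ref{multiplier}}

Let $x=a/b\in[0,\infty]$. We set
\begin{equation*}
m=\varphi\alpha,\qquad n=\varphi\beta,\qquad F=\varphi^2\gamma,
\end{equation*}
where $\varphi,\alpha,\beta,\gamma$ are the following linear forms. All decimals in this table are exact.

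\begin{center}
\small
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{c|c|c|c|c|c}
 & $x$ & $\varphi$ & $\alpha$ & $\beta$ & $\gamma$\\ \hline
I & $[0,0.05]$ & $a$ & $1.9b-10.4a$ & $7b+0.4a$ & $1.75b-11a$\\
II & $[0.05,0.2]$ & $a$ & $1.54b-3.2a$ & $6.96b+1.2a$ & $1.31b-2.2a$\\
III & $[0.2,0.5]$ & $a$ & $1.1b-a$ & $7b+a$ & $0.97b-0.5a$\\
IV & $[0.5,\infty]$ & $a+b$ & $0.2b$ & $0.5b+4a$ & $0.2a-0.02b$
\end{tabular}
\end{center}

For $b=1$ and $a=0.05,\ 0.2,\ 0.5$, the two adjacent sectors give the same values of $(m,n,F)$, namely
\begin{equation*}
(0.069,\ 0.351,\ 0.003),\qquad(0.18,\ 1.44,\ 0.0348),\qquad(0.3,\ 3.75,\ 0.18).
\end{equation*}
So the three functions are continuous. On each sector, away from the origin, $\alpha\geq0$ and $\beta,\gamma>0$. Also $m(a,0)=0$.

\medskip

(1). Take $b=1$. On sectors I, II and III, the left hand side minus the right hand side is $x^2$ times
\begin{equation*}
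0.15-1.7x+7.2x^2,\qquad0.07+0.18x+1.6x^2,\qquad0.13+0.4x-x^2,
\end{equation*}
respectively. Each is positive on its interval. On sector IV, with $x=0.5+t$, the difference is
\begin{equation*}
0.02+1.11t+9.52t^2+16.6t^3+4t^4>0.
\end{equation*}

\medskip

(2). On sectors I, II and III we have $\beta\leq7.5b$. On sector IV we have $b\leq2a$, so $n=4a^2+4.5ab+0.5b^2\leq4a^2+5.5ab$.

\medskip

(3). We reduce the inequality to the edges of the sectors by concavity. The coefficients $-2m/b$, $2(n-m)/(a+b)$ and $2n/a$ in $B(p)$ are bounded below by the following linear forms $t_1$, $t_2$ and $t_3$.

\begin{center}
\small
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{c|c|c|c}
 & $t_1$ & $t_2$ & $t_3$\\ \hline
I & $-2.76a-0.013b$ & $9a$ & $2\beta$\\
II & $-1.48a-0.1b$ & $9a$ & $2\beta$\\
III & $-0.8a-0.245b$ & $9a$ & $2\beta$\\
IV & $-0.4(a+b)$ & $8a+0.6b$ & $8a+9b$
\end{tabular}
\end{center}

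Indeed, on sectors I, II and III with $b=1$, the difference $-2m-t_1$ equals
\begin{equation*}
20.8(x-0.025)^2,\qquad6.4(x-0.125)^2,\qquad2(x-0.35)^2,
\end{equation*}
respectively. On these sectors the linear inequality $\beta-\alpha\geq4.5(a+b)$ holds at the edges, which gives the bound by $t_2$. On sector IV, $2n/a-t_3=b^2/a$. The remaining bounds are equalities.

We have $L+dF=\varphi U$, where
\begin{equation*}
U=-\alpha(p_1+p_2)+\beta(p_2+p_3)+2\gamma\,d\varphi+\varphi\,d\gamma.
\end{equation*}
So it suffices to prove that
\begin{equation*}
K(p)=hN(p)-(p_1+p_2)dm+(p_2+p_3)dn+\sum_{i=1}^3t_ip_i^2-\frac{U^2}{8\gamma}\geq0.
\end{equation*}
Fix $p$ and a sector. The function $h$ is concave in $(a,b)$, and $N(p)\geq0$. The function $U^2/\gamma$ is convex, because $U$ and $\gamma$ are linear and $\gamma>0$. The other terms are linear. Thus $K(p)$ is concave and homogeneous of degree one in $(a,b)$, and it is enough to check one point on each edge of each sector.

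At the points $(0,1)$, $(0.05,1)$, $(0.5,1)$ and $(1,0)$, the values of $h$ are $0.08$, $0.20375$, $0.4925$ and $0.275$. At $(0.2,1)$ we replace $h$ by the smaller number $0.33$. This leaves eight quadratic forms $\sum K_{ij}p_ip_j$, whose symmetric matrices have rational entries. For example, on sector II at $(0.2,1)$,
\begin{equation*}
\begin{split}
K(p)={}&0.33N(p)-0.752p_1^2+10.064p_2^2+27.888p_3^2\\
&-5.58p_1p_2-4.868p_1p_3+22.108p_2p_3\\
&-\frac{(-1.676p_1+7.862p_2+9.538p_3)^2}{6.96}.
\end{split}
\end{equation*}
The table below lists the entries of all eight matrices, rounded to three decimals. Its last two columns are lower bounds for the pivots
\begin{equation*}
d_2=K_{22}-\frac{K_{23}^2}{K_{33}},\qquad d_1=\frac{\det K}{K_{33}d_2}
\end{equation*}
of the exact matrices.

\begin{center}
\footnotesize
\renewcommand{\arraystretch}{1.2}
\setlength{\tabcolsep}{4pt}
\begin{tabular}{c|c|rrrrrr|rr}
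 & $(a,b)$ & $K_{11}$ & $K_{12}$ & $K_{13}$ & $K_{22}$ & $K_{23}$ & $K_{33}$ & $d_2$ & $d_1$\\ \hline
I & $(0,1)$ & $0.124$ & $-0.103$ & $-0.080$ & $0.137$ & $0.080$ & $14.320$ & $0.13$ & $0.04$\\
I & $(0.05,1)$ & $0.362$ & $-0.697$ & $-0.803$ & $1.719$ & $1.559$ & $16.809$ & $1.57$ & $0.07$\\
II & $(0.05,1)$ & $0.402$ & $-0.156$ & $-0.325$ & $0.737$ & $0.036$ & $14.808$ & $0.73$ & $0.36$\\
II & $(0.2,1)$ & $0.164$ & $-0.567$ & $-0.467$ & $2.503$ & $0.610$ & $16.137$ & $2.47$ & $0.02$\\
III & $(0.2,1)$ & $0.510$ & $0.215$ & $-0.040$ & $1.494$ & $-1.181$ & $13.919$ & $1.39$ & $0.47$\\
III & $(0.5,1)$ & $0.208$ & $0.388$ & $0.520$ & $4.554$ & $-1.319$ & $14.146$ & $4.43$ & $0.14$\\
IV & $(0.5,1)$ & $0.320$ & $0.549$ & $0.614$ & $4.570$ & $-1.564$ & $11.807$ & $4.36$ & $0.19$\\
IV & $(1,0)$ & $0.284$ & $-0.023$ & $-0.157$ & $5.900$ & $-2.627$ & $6.080$ & $4.76$ & $0.27$
\end{tabular}
\end{center}

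In every row $K_{33}$, $d_2$ and $d_1$ are positive. Hence all eight forms are positive definite, which proves (3).
\qed

\end{document}
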